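# Polar testing for weighted Fourier inequalities, and Sawyer's Hardy problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the inequality $\|u\hat f\|_q\le C\|vf\|_p$ on $\mathbb R^d$, for all $1<p<q<\infty$, when the weights are monotone in each variable or, more generally, in finitely many seminorms. Unless $q=p'$, one of the two weights may be completely arbitrary. The criterion is a test on translates of polar convex bodies, and for $d\ge2$ we find the exact range of exponents in which it works against an arbitrary weight. For large $q$, monotonicity of one weight along rays suffices. The results extend to weighted rearrangement invariant spaces. We also characterize the two-weight inequality for the $d$-dimensional Hardy operator for all $d$ and $p<q$, and show that Sawyer's theorem for $p=q$ fails in every dimension $d\ge3$.

## 1. Introduction

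Let $\hat f(\xi)=\int e^{-2\pi ix\cdot\xi}f(x)\,dx$ and $1<p,q<\infty$. Weights are Borel functions with values in $[0,\infty]$, and $0\cdot\infty=0$. We write $s=1/v$ and assume that $u$ and $s$ are finite almost everywhere. Let $\mathcal N$ be the best constant in
$$\|u\hat f\|_q\le \mathcal N\|vf\|_p,\qquad f\in L^1(\mathbb R^d).\tag{1}$$
The problem of deciding when $\mathcal N<\infty$ goes back to Muckenhoupt [M1]. In full generality it contains the Fourier restriction problem.

The natural necessary condition is the finiteness of the *polar constant*
$$\mathcal A=\sup_{K,x,\xi}\ \|s1_{x+K}\|_{p'}\,\|u1_{\xi+K^\circ}\|_q .$$
Here $K$ runs over the origin-symmetric convex bodies, and $K^\circ=\{\xi:|x\cdot \xi|\le1\ \forall x\in K\}$.

### Previous results

- Heinig [H], Jurkat–Sampson [JS] and Muckenhoupt [M2] characterized (1) for $p\le q$ when **both** $u$ and $s$ are **radially** decreasing. Saucedo and Tikhonov [ST] settled $q<p$ for the same weights. These results rest on rearrangements, which discard the geometry of the weights.
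- The necessity of the polar condition appears in [DGT] and [B]. Berndt [B] also gave sufficient conditions under reverse Hölder hypotheses.
- Aguilera and Harboure [AH] studied the case where one weight is constant. For $p=q=2$, Kerman and Sawyer [KS] used trace inequalities to treat a regular monotone weight against an arbitrary one.
- Mastyło and Sinnamon [MS] showed that if $u=v$, then the weight must be bounded above and below. They proved the same for boundedness on a weighted rearrangement invariant (r.i.) space.

Weights that are monotone in each variable lead to the Hardy operator
$$I_df(y)=\int_0^{y_1}\!\!\cdots\int_0^{y_d}f(x)\,dx,\qquad y\in(0,\infty)^d.$$
In 1985 Sawyer [S] characterized its two-weight inequality for $d=2$ and $p\le q$ by three testing conditions. Stepanov and Ushakova [SU] showed that one of them suffices when $d=2$ and $p<q$. For $d\ge3$, characterizations were known only under extra hypotheses, such as one weight being a product; see [SU, §§1, 4].

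### New results

We use three classes of weights, each contained in the next. A weight $s$ is:

- *coordinatewise decreasing* if $s(y)\le s(x)$ whenever $|x_i|\le|y_i|$ for all $i$;
- *seminorm-decreasing* if $s=S(\rho_1,\dots,\rho_N)$, where the $\rho_i$ are nonzero seminorms and $S$ is Borel and nonincreasing in each variable;
- *ray-decreasing* if $t\mapsto s(tx)$ is nonincreasing on $(0,\infty)$ for each $x$.

The second class contains all radially decreasing weights and all decreasing functions of the distances $|x_i-x_j|$. The third imposes no condition in the angular variable.

**Theorem 1.** *We have $\mathcal N\approx\mathcal A$ in each of the following cases.*

| | Exponents | $s=1/v$ | $u$ |
|---|---|---|---|
| (a) | $q>\max(p,p')$ | seminorm-decreasing | arbitrary |
| (b) | $p<q<p'$ | arbitrary | seminorm-decreasing |
| (c) | $p<q=p'$ | seminorm-decreasing | seminorm-decreasing |
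| (d) | $q>d\max(p,p')$ | ray-decreasing | arbitrary |
| (e) | $p=q>2$ | radially decreasing | arbitrary |

*The constants depend only on $d,p,q$ and the seminorms. In (a), (d) and (e), $u^q\,d\xi$ may be replaced by any Borel measure.*

Cases (a)–(c) together cover all $p<q$. Cases (d) and (e) also have dual forms.

For a box $R=\prod[-a_i,a_i]$, put $R^*=\prod[-1/a_i,1/a_i]$. If $s$ in (a) is coordinatewise decreasing, we prove the more explicit formula
$$\mathcal N\approx\mathcal A_{\rm box}:=\sup_{R,\xi}\|s1_R\|_{p'}\|u1_{\xi+R^*}\|_q.\tag{2}$$

**Theorem 2 (sharpness).** *Let $d\ge2$.*

1. *If $q\le\max(p,p')$, then $\mathcal N/\mathcal A$ is unbounded over all $u$ and all coordinatewise decreasing $s$.*
2. *If $q<(d-1)p'$, then $\mathcal N/\mathcal A$ is unbounded over all $u$ and all ray-decreasing $s$.*

Thus the ranges in (a) and, by duality, (b) are exact, and neither weight in (c) can be arbitrary. For $p\le2$, the factor $d$ in (d) cannot be lowered below $d-1$.

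Cases (a) and (d) hold for much more general spaces. A *target norm of exponent $q$* is a homogeneous, subadditive functional $\|\cdot\|_Y$ on measurable functions, with values in $[0,\infty]$, that is monotone in $|g|$, has the Fatou property, and satisfies
$$\Big\|\sum g_i\Big\|_Y^q\le\sum\|g_i\|_Y^q\quad\text{for disjointly supported }g_i.$$
Examples are $L^q(\mu)$, and $\|ug\|_Z$ for any weight $u$ and any r.i. space $Z$ satisfying this inequality.

A function lattice is *$r$-concave* if $\sum\|g_i\|^r\le\|(\sum|g_i|^r)^{1/r}\|^r$, and *$r$-convex* if the reverse inequality holds. We write $X'$ for the associate space of $X$.

**Theorem 3.** *Let $2\le r<\infty$, let $X$ be an $r'$-convex and $r$-concave r.i. space on $\mathbb R^d$, and let $Y$ be a target norm of exponent $q$ on the Borel functions on $\mathbb R^d$. Suppose that $s$ is seminorm-decreasing and $q>r$, or that $s$ is ray-decreasing and $q>dr$. Then the best constant in $\|\hat f\|_Y\le C\|vf\|_X$, $f\in L^1$, is comparable to*
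$$\sup_{K,x,\xi}\|s1_{x+K}\|_{X'}\|1_{\xi+K^\circ}\|_Y.$$

For the Hardy operator, put $\sigma=v^{-p'}$ and $w=u^q$. We identify weights with the measures they define, and write $I_d^*$ for the adjoint of $I_d$.

**Theorem 4 (Sawyer's problem).**

1. *Let $d\ge1$ and $p<q$. For arbitrary weights, the best constant in $\|uI_df\|_q\le C\|vf\|_p$, $f\ge0$, is comparable to*
$$\mathcal B=\sup_{a\in(0,\infty)^d}\big(I_d\sigma(a)\big)^{1/p'}\big(I_d^*w(a)\big)^{1/q}.$$
2. *Let $d\ge3$ and $p=q$. There are positive finite weights for which this inequality fails, although for **all** measurable sets $E,F$,*
$$\int I_d(1_E\sigma)^p\,w\le C\sigma(E),\qquad \int I_d^*(1_Fw)^{p'}\sigma\le Cw(F).\tag{3}$$

Sawyer's three conditions follow from (3) with $E$ and $F$ orthants. Hence, for $p\le q$, they characterize the Hardy inequality exactly when $d\le2$ or $p<q$.

We do not give a replacement criterion for $p=q$, $d\ge3$, or criteria for $q<p$. The problem (1) with two arbitrary weights remains open.

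## 2. A truncation lemma

The main tool is a geometric form of the Christ–Kiselev lemma [CK]. Christ and Kiselev divide a line into pieces of equal mass. We use instead the following theorem of Chazelle and Friedman ([CF]; see [Ma, Theorem 6.5.3]).

**Cutting theorem.** *Given $n$ hyperplanes in $\mathbb R^D$ and $1<\Lambda\le n$, one can subdivide $\mathbb R^D$ into at most $C_D\Lambda^D$ convex cells (possibly unbounded simplices) so that the interior of each cell meets at most $n/\Lambda$ of the hyperplanes.*

Let $\mathcal X$ be an $r$-concave Banach lattice of functions on a measure space $\Theta$, where $1\le r<\infty$. Let $Y$ be a target norm of exponent $q$ on a measurable space $\Gamma$.

A *kernel* is a measurable function $k$ on $\Theta\times\Gamma$ such that $T_ka(y)=\int k(\theta,y)a(\theta)\,d\theta$ converges absolutely for all $a\in\mathcal X$ and $y\in\Gamma$. Write $\|k\|$ for the norm of $T_k:\mathcal X\to Y$.

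Call a measurable set $G\subset\Theta\times\Gamma$ a *half-space relation of dimension $D$* if there is a measurable $\pi:\Gamma\to\mathbb R^D$ with finite range such that each section $G_\theta$ is the preimage under $\pi$ of an open or closed half-space.

**Lemma 5.** *Let $G$ be an intersection of $n$ half-space relations of dimension $D$, and let $q>Dr$. If the kernel $k$ vanishes outside $G$, then*
$$\|k\|\le C(D,q,r)^n\sup_{A\times B\subset G}\|k1_{A\times B}\|,$$
*where the supremum is over measurable product sets.*

*Proof.* It suffices to treat $n=1$. For larger $n$, apply that case to $k$ and the first relation, then to each $k1_{A\times B}$ and the second relation, and so on.

Let $M$ be the supremum, assumed finite, and let $Z=\pi(\Gamma)$. Since $G$ is a disjoint union of $|Z|$ product sets, $\|k\|\le|Z|M<\infty$.

Fix $a$ with $\|a\|_{\mathcal X}=1$. Partition $\Theta$ into classes $\Theta_1,\dots,\Theta_N$ according to the set $\pi(G_\theta)\subset Z$. By $r$-concavity,
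$$\Phi(t)=\Big\|\sum_i t_i^{1/r}|a|1_{\Theta_i}\Big\|_{\mathcal X}^r$$
is concave on $[0,\infty)^N$. It is also nonnegative and homogeneous of degree one. A supporting hyperplane at $(1,\dots,1)$ therefore gives $\lambda_i\ge0$ with $\sum\lambda_i=1$ and $\Phi(t)\le\sum\lambda_it_i$. In particular, for every set $J$ of indices,
$$\Big\|a\sum_{i\in J}1_{\Theta_i}\Big\|_{\mathcal X}^r\le\sum_{i\in J}\lambda_i.\tag{4}$$

Let $\Lambda>1$, and take an integer $N'\ge\max(N,\Lambda)$. For each class $i$, choose $\lceil N'\lambda_i\rceil$ hyperplanes that miss $Z$ and cut off the subset of $Z$ belonging to that class. After a small perturbation all these hyperplanes are distinct. Their total number lies between $N'$ and $2N'$. Apply the cutting theorem to them.

Each $z\in Z$ is the centre of a ball that misses all the hyperplanes. Assign $z$ to a cell whose interior meets this ball. For a cell $\Delta$, let $B_\Delta$ be the preimage under $\pi$ of the points assigned to it. The sets $B_\Delta$ partition $\Gamma$.

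For nonempty $B_\Delta$, let $A_\Delta=\{\theta:G_\theta\supset B_\Delta\}$. Let $C_\Delta$ be the set of $\theta$ for which $G_\theta$ meets $B_\Delta$ without containing it. This is a union of classes. If $\Theta_i\subset C_\Delta$, then by convexity every hyperplane chosen for $i$ meets the interior of $\Delta$. The corresponding $\lambda_i$ thus sum to at most $2/\Lambda$, and (4) gives $\|a1_{C_\Delta}\|_{\mathcal X}\le(2/\Lambda)^{1/r}$.

Since $k$ vanishes outside $G$,
$$1_{B_\Delta}T_ka=T_{k1_{A_\Delta\times B_\Delta}}a+1_{B_\Delta}T_k(a1_{C_\Delta}).$$
Summing the $q$-th powers of the norms over the cells, and taking the supremum over $a$, we get
$$\|k\|\le(C_D\Lambda^D)^{1/q}\big(M+(2/\Lambda)^{1/r}\|k\|\big).$$
Because $D/q<1/r$, we can choose $\Lambda=\Lambda(D,q,r)$ so that the coefficient of $\|k\|$ on the right is at most $1/2$. ∎

## 3. Proof of Theorem 4

### Part 1

Necessity follows by testing on functions supported in $\{x\le a\}$, where $\le$ is the coordinatewise order.

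For sufficiency, let $\Theta=\Gamma=(0,N)^d$ and $\pi_i(y)=2^{-l}\lfloor2^ly_i\rfloor$. Put
$$G=\{(x,y):x_i\le\pi_i(y)\text{ for all }i\},\qquad k(x,y)=\min(s(x),N)\,1_G(x,y).$$
Take $\mathcal X=L^p$, $r=p$ and $Y=L^q(w)$. The set $G$ is an intersection of $d$ half-space relations of dimension one.

If $A\times B\subset G$ is nonempty, put $a_i=\min_B\pi_i$. Then $A\subset\{x\le a\}$ and $B\subset\{y\ge a\}$, so Hölder's inequality gives $\|k1_{A\times B}\|\le\mathcal B$. By Lemma 5, $\|k\|\lesssim\mathcal B$. Let $l,N\to\infty$ and use monotone convergence. ∎

### Part 2

**A finite model.** Fix $m\ge1$ and put $L=2^m$. Let $\mathcal T$ be the set of closed dyadic intervals $x\subset[0,1]$ of generation $g(x)\in\{0,\dots,L-1\}$. Write $b(x)=2^{-g(x)}$ for the length of $x$.

For $1\le k\le m$, let $\mathcal P_k$ be the set of chains
$$y=\{x_t\supset x_{t+1}\supset\dots\supset x_{t+2^k-1}\}\subset\mathcal T,\qquad g(x_i)=i,\quad 2^k\mid t.$$
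Let $\beta(y)$ be the length of the smallest member of $y$. For all $x$ and $k$,
$$\sum_{y\in\mathcal P_k,\ y\ni x}\beta(y)=b(x).\tag{5}$$
Define
$$\sigma(x)=b(x)^{1-p'},\qquad w(y)=m^{-1}2^{k(1-p)}\beta(y)\quad(y\in\mathcal P_k),$$
$$Tf(y)=\sum_{x\in y}f(x)\sigma(x),\qquad T^*h(x)=\sum_{y\ni x}h(y)w(y).$$
Note that $\sigma^{1-p}=b$.

For $f=1/\sigma$ we have $\|f\|_{L^p(\sigma)}^p=\sum_x b(x)=L$. Also $Tf=2^k$ on $\mathcal P_k$, and $\sum_{\mathcal P_k}\beta=2^{-k}L$ by (5). Hence $\|Tf\|_{L^p(w)}^p=L$, and $\|T\|\ge1$.

Along a chain, $\sigma$ grows geometrically, so $(T1_E(y))^p\lesssim\sum_{x\in y\cap E}\sigma(x)^p$. By (5),
$$\|T1_E\|_{L^p(w)}^p\lesssim m^{-1}\sum_{x\in E}\sigma(x)^pb(x)=m^{-1}\sigma(E).\tag{6}$$

For a set $F$ of chains, put
$$\theta_k(x)=\frac1{b(x)}\sum_{y\in F\cap\mathcal P_k,\ y\ni x}\beta(y)\in[0,1],\qquad S(x)=\sum_k2^{-kp}\theta_k(x).$$
Then $w(F)=m^{-1}\sum_xb(x)S(x)$, and
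$$T^*1_F=\frac bm\sum_k2^{k(1-p)}\theta_k\le\frac bm\sum_k\min(2^{k(1-p)},2^kS)\lesssim\frac bmS^{1/p'}.$$
Since $\sigma b^{p'}=b$,
$$\|T^*1_F\|_{L^{p'}(\sigma)}^{p'}\lesssim m^{1-p'}w(F).\tag{7}$$

Now replace $w$ by $mw$. The constants in (6) and (7) become independent of $m$, while $\|T\|\ge m^{1/p}$.

**Realization in three dimensions.** Send $x=[\alpha,\gamma]$ to the integer point $P(x)=(2^L\alpha,-2^L\gamma,-g(x))$. Send a chain $y$ with first generation $t$ and smallest member $[\alpha',\gamma']$ to $P(y)=(2^L\alpha',-2^L\gamma',-t)$. Then $x\in y$ if and only if $P(x)\le P(y)$.

Spread the mass $\sigma(x)$ uniformly over $P(x)-(0,\frac13)^3$, and the mass $w(y)$ over $P(y)+(0,\frac13)^3$. This preserves the order relations, so $T$ becomes the Hardy operator for these weights.

A measurable set now corresponds to a function with values in $[0,1]$ on the finite model. The layer-cake formula and Jensen's inequality extend (6) and (7) to such functions, with their integrals on the right. Thus (3) holds uniformly in $m$.

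By increasing affine maps in each coordinate, move the measures of the $m$-th model into
$$(m,m+1)\times\big(\tfrac1{m+1},\tfrac1m\big)\times(0,1).$$
Points in different blocks are incomparable. The sums of these measures therefore satisfy (3), and the Hardy inequality fails for them. For $d>3$, multiply $\sigma$ by $1_{(0,1)}$ and $w$ by $1_{(1,2)}$ in each extra variable.

It remains to make the weights positive. Both $I_d\sigma$ and $I_d^*w$ are finite everywhere. Choose a bounded $\sigma_0>0$ with $\int(I_d^*w)^{p'-1}\sigma_0<\infty$, and then a bounded $w_0>0$ with $\int(I_d(\sigma+\sigma_0))^{p-1}w_0<\infty$. By Minkowski's and Hölder's inequalities, the Hardy inequality holds for the pairs $(\sigma_0,w)$ and $(\sigma+\sigma_0,w_0)$. So $(\sigma+\sigma_0,w+w_0)$ is still a counterexample. ∎

## 4. Proof of Theorem 3 and Theorem 1(a), (b), (d)

In this section $\mathcal A$ denotes the supremum in Theorem 3. We write $f=sh$, with $h$ Borel, so the inequality reads $\|\widehat{sh}\|_Y\le C\|h\|_X$. We use the fact that, for $t\ge1$, the body $tK$ is covered by at most $(2t+1)^d$ translates of $K$.

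### 4.1. Preliminaries

**Necessity.** Let $h\ge0$ be supported in $x_0+K/8$, with $sh\in L^1$. Put $f=e^{2\pi ix\cdot\xi_0}sh$. Then $|\hat f|\ge\cos(\pi/4)\int sh$ on $\xi_0+K^\circ$. Take the supremum over $\|h\|_X\le1$, and cover $K$ by translates of $K/8$. This bounds $\mathcal A$ by a multiple of the best constant.

From now on assume that $\mathcal A<\infty$ and that $\|\cdot\|_Y$ is not identically zero. Then $s1_B\in X'$ for every ball $B$.

**Dilations.** Since dilations are bounded on r.i. spaces, replacing $s$ by $s(\cdot/C)$, with $C\ge1$, increases $\mathcal A$ by at most the factor $C^d$.

**Sets on which the phase is nearly constant.** Suppose that $E,F$ are bounded and that $|x\cdot(\xi-\xi')|\le4d$ for $x\in E$ and $\xi,\xi'\in F$. Then
$$\|s(\cdot/2)1_E\|_{X'}\|1_F\|_Y\lesssim\mathcal A.\tag{8}$$
Indeed, let $K$ be the closed convex hull of $E$, $-E$ and a sufficiently small ball about the origin. Then $F$ lies in a translate of $4dK^\circ$.

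If moreover $|x_i||\xi_i-\xi_i'|\le4$ for each $i$, we may take instead the smallest centred box $R$ containing $E$. (We may assume $|E|>0$.) Then $F$ lies in a translate of $4R^*$, so only the box condition is needed.

**Sampling.** We use the Plancherel–Pólya estimate: if $g$ is supported in $[-2,2]^n$ and $r\ge2$, then
$$\Big(\sum_{m\in\mathbb Z^n}\sup_{m+[0,1)^n}|\hat g|^r\Big)^{1/r}\lesssim\|g\|_{r'}.\tag{9}$$
To see this, write $\hat g=\hat g*\psi$ with a fixed Schwartz function $\psi$. By Hölder's inequality, the $m$-th term is at most $C\int|\hat g(\eta)|^r(1+|\eta-m|)^{-n-1}d\eta$. Sum over $m$ and apply the Hausdorff–Young inequality.

### 4.2. A positive majorant

We first treat two cases. In each, we attach to almost every $x$ a cell containing $x$, a probability measure $\nu_x$ on that cell, and a tiling $\{S_{x,m}\}_{m\in\mathbb Z^n}$ of frequency space.

*Coordinatewise decreasing $s$.* Here $n=d$. The cell is the dyadic box $\prod\pm[2^{j_i},2^{j_i+1})$ containing $x$, with normalized Lebesgue measure. The tiles are the boxes
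$$S_{x,m}=\{\xi:m_i\le2^{j_i}\xi_i<m_i+1\text{ for all }i\}.$$

*Ray-decreasing $s$.* Here $n=1$. With $\omega=x/|x|$, the cell is the segment $\{t\omega:2^j\le t<2^{j+1}\}$ containing $x$, with normalized measure $t^{d-1}dt$. The tiles are the slabs
$$S_{x,m}=\{\xi:m\le2^j\omega\cdot\xi<m+1\}.$$

In both cases, $\mathbb Eg(x)=\int g\,d\nu_x$ preserves integrals and is a contraction on $L^1$ and on $L^\infty$. For rays this follows from polar coordinates. Hence $\mathbb E$ is a contraction on every r.i. space [BS, Theorem III.2.2]. By $r'$-convexity, $g\mapsto\||g|^{1/r'}\|_X^{r'}$ is an r.i. norm. Therefore
$$\|(\mathbb E|h|^{r'})^{1/r'}\|_X\le\|h\|_X.\tag{10}$$

Define
$$a(x,m)=s(x/2)^{-1}\sup_{\xi\in S_{x,m}}|\widehat{f\nu_x}(\xi)|,$$
with $a(x,m)=0$ if $s(x/2)=0$. Monotonicity gives $|f|\le s(x/2)|h|$ on the cell of $x$. Rescaling the cell and applying (9), we obtain
$$\|a(x,\cdot)\|_{\ell^r}\lesssim(\mathbb E|h|^{r'}(x))^{1/r'}.$$
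Also $\hat f(\xi)=\int\widehat{f\nu_x}(\xi)\,dx$. Together with (10), these give
$$|\hat f(\xi)|\le\int\sum_m s(x/2)\,a(x,m)\,1_{S_{x,m}}(\xi)\,dx,\qquad \|a\|_{X(\ell^r)}\lesssim\|h\|_X.\tag{11}$$

### 4.3. Applying the lemma

Suppose first that $f$ has bounded support. Then $a(x,\cdot)=0$ outside some ball $B(0,L)$. Take
$$\Theta=B(0,L)\times\mathbb Z^n,\qquad\mathcal X=X(\ell^r),\qquad\Gamma=[-N,N]^d.$$
The lattice $\mathcal X$ is $r$-concave because $X$ is.

For $0<\delta\le1/L$, let $\pi(\xi)=\delta\lfloor\xi/\delta\rfloor$, taken coordinatewise. Put
$$G=\{((x,m),\xi):\pi(\xi)\in S_{x,m}\},\qquad k=s(x/2)1_G.$$
In the coordinatewise case, $G$ is an intersection of $2d$ half-space relations of dimension $1$. In the ray case, it is an intersection of two relations of dimension $d$. So the hypothesis on $q$ in Theorem 3 is exactly that of Lemma 5.

Let $A\times B\subset G$ be nonempty, and let $E$ be the projection of $A$ to the $x$ variable. The tiles attached to a given $x$ are disjoint. Hence each $x\in E$ has exactly one $m$ with $(x,m)\in A$, and Hölder's inequality gives
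$$\|k1_{A\times B}\|\le\|s(\cdot/2)1_E\|_{X'}\|1_B\|_Y.$$
For $x\in E$ and $\xi,\xi'\in B$, the points $\pi(\xi)$ and $\pi(\xi')$ lie in the same tile attached to $x$. Thus $|x\cdot(\xi-\xi')|\le4d$. In the coordinatewise case we even have $|x_i||\xi_i-\xi_i'|\le4$.

By (8) and Lemma 5, $\|k\|\lesssim\mathcal A$. Now (11) gives
$$\|1_\Gamma\cdot(\hat f\circ\pi)\|_Y\lesssim\mathcal A\|h\|_X.$$
Let $\delta\to0$ and then $N\to\infty$, using the continuity of $\hat f$ and the Fatou property. Truncation and the Fatou property remove the support assumption on $f\in L^1$.

This proves Theorem 3 for coordinatewise decreasing and ray-decreasing weights. It also proves (2), since $R^*\subset dR^\circ$ gives $\mathcal A_{\rm box}\lesssim\mathcal A$.

### 4.4. Seminorm-decreasing weights

Let $s=S(\rho_1,\dots,\rho_N)$. Choose finite sets $\mathcal L_i$ of nonzero linear forms with
$$\max_{\ell\in\mathcal L_i}|\ell|\le\rho_i\le C\max_{\ell\in\mathcal L_i}|\ell|.$$
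Let $\mathcal L$ be a finite spanning set of forms containing every $\mathcal L_i$.

For an ordered basis $\mathbf b=(\ell_1,\dots,\ell_d)$ drawn from $\mathcal L$, put $\tau_k=\max_{j\le k}|\ell_j|$. Let $k(i)$ be the least $k$ with $\mathcal L_i\subset\operatorname{span}(\ell_1,\dots,\ell_k)$, and define
$$s_{\mathbf b}=S(\tau_{k(1)},\dots,\tau_{k(N)}).$$
We claim that, for some $C\ge1$,
$$s(x)\le\max_{\mathbf b}s_{\mathbf b}(x)\le s(x/C).\tag{12}$$

The second inequality holds because $\rho_i\le C\tau_{k(i)}$.

For the first, fix $x$ and choose $\mathbf b$ greedily: let $\ell_k$ minimize $|\ell(x)|$ among the forms of $\mathcal L$ outside $\operatorname{span}(\ell_1,\dots,\ell_{k-1})$. Then $|\ell_k(x)|=\tau_k(x)$. Some $\ell\in\mathcal L_i$ is still available at step $k(i)$, so $\rho_i(x)\ge|\ell(x)|\ge\tau_{k(i)}(x)$. This proves (12).

Thus $f=\sum_{\mathbf b}s_{\mathbf b}h_{\mathbf b}$, with disjointly supported terms and $|h_{\mathbf b}|\le|h|$. By (12), each $s_{\mathbf b}$ has polar constant $O(\mathcal A)$. Each becomes coordinatewise decreasing after a volume-preserving linear change of variables. Such a change, with the dual change in $\xi$, preserves the norm of $X$, polarity and the class of target norms. Theorem 3 follows from §4.3. ∎

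Taking $X=L^p$, $r=\max(p,p')$ and $Y=L^q(\mu)$ gives Theorem 1(a) and (d). By duality, (1) is equivalent to $\|s\hat g\|_{p'}\le\mathcal N\|g/u\|_{q'}$, which has the same polar constant. Applying (a) to this inequality gives (b).

## 5. Proof of Theorem 1(c), (e)

Necessity was proved in §4.1. Put $\mu=u^q\,d\xi$, and assume that $\mu\ne0$ and $\mathcal A<\infty$.

### Case (c)

Apply (12) to both $s$ and $u$. We may then assume that each is a decreasing function of seminorms whose kernels form a flag.

The annihilators of the kernels for $s$, and the kernels for $u$, are two flags in frequency space. Any two flags admit a basis such that each of their subspaces is spanned by basis vectors. In this basis and its dual, every seminorm involved is comparable to a maximum of moduli of coordinates. Each weight therefore lies below a coordinatewise decreasing weight, which in turn lies below a dilate of the original. So we may assume that both weights are coordinatewise decreasing.

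Restrict both variables to the set where all coordinates have modulus in $[2^{-N},2^N]$. Our estimates will be uniform in $N$. Put $\pi_i(\xi)=2^{\lfloor\log_2|\xi_i|\rfloor}$. The $2^d$ sets
$$G_I=\{(x,\xi):|x_i|\pi_i(\xi)\le1\text{ for }i\in I,\ \ |x_i|\pi_i(\xi)>1\text{ for }i\notin I\},\qquad I\subset\{1,\dots,d\},$$
partition the product space. Apply Lemma 5 to the kernel $s(x)e^{-2\pi ix\cdot\xi}1_{G_I}$, with $\mathcal X=L^p$, $Y=L^q(\mu)$, $r=p$ and $D=1$. It remains to bound this kernel on a nonempty product set $A\times B\subset G_I$.

Put $a_i=1/\max_B\pi_i$ for $i\in I$, and $a_i=1/\min_B\pi_i$ for $i\notin I$. On $A\times B$,
$$|x_i|\le a_i,\ \ |\xi_i|\le2/a_i\quad(i\in I),\qquad |x_i|\ge a_i,\ \ |\xi_i|\ge1/a_i\quad(i\notin I).$$
Hence $s(x)\le s_0(x_I)$ on $A$ and $u(\xi)\le u_0(\xi_I)$ on $B$, where
$$s_0(x_I)=s(x_I,a_{I^c})\prod_{i\in I}1_{|x_i|\le a_i},\qquad u_0(\xi_I)=u(\xi_I,1/a_{I^c})\prod_{i\in I}1_{|\xi_i|\le2/a_i}.$$
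Use the Hausdorff–Young inequality in the variables outside $I$, and Minkowski's and Hölder's inequalities in the others. Since $q=p'>2$, this gives
$$\|u1_B\,\widehat{sh1_A}\|_q\le\|u_0\|_q\|s_0\|_q\|h\|_p.$$

Let $R=\prod[-a_i,a_i]$. By monotonicity,
$$\|s_0\|_q^q\prod_{i\notin I}a_i\le\int_Rs^q,\qquad \|u_0\|_q^q\prod_{i\notin I}a_i^{-1}\le\int_{2R^*}u^q.$$
Multiplying these gives $\|u_0\|_q\|s_0\|_q\lesssim\mathcal A$. ∎

### Case (e)

Put $\sigma=s^{p'}$. We may assume $\sigma\neq0$ and rescale $\mu$ so that $\mathcal A=1$. Set
$$f_j=f1_{\{2^j\le|x|<2^{j+1}\}},\qquad\Sigma_j=\sigma(B(0,2^j)).$$
Let $c_{j,m}$ be the supremum of $|\hat f_j|$ on the cube $2^{-j}(m+[0,1)^d)$. This cube has $\mu$-measure $O(\Sigma_j^{1-p})$. By (9) with $r=2$, Hölder's inequality and monotonicity,
$$\|c_{j,\cdot}\|_{\ell^2}\lesssim2^{jd/p'}\|f_j\|_p\lesssim(\Sigma_j-\Sigma_{j-1})^{1/p'}\|vf_j\|_p.$$

Group the indices into the sets $J_l=\{j:2^l<\Sigma_j\le2^{l+1}\}$. Indices with $\Sigma_j=0$ contribute nothing. Put
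$$\phi_l=\sum_{j\in J_l}|\hat f_j|,\qquad H_l^p=\sum_{j\in J_l}\|vf_j\|_p^p,\qquad\lambda=2^{p-1}.$$
Hölder's inequality gives $\sum_{j\in J_l}\|c_{j,\cdot}\|_{\ell^2}\lesssim\lambda^{l/p}H_l$. Hence
$$\|\phi_l\|_\infty\lesssim\lambda^{l/p}H_l,\qquad\|\phi_l\|_{L^2(\mu)}\lesssim\lambda^{l(1/p-1/2)}H_l.$$
Now use the discrete $J$-method description of $(L^2(\mu),L^\infty(\mu))_{1-2/p,\,p}=L^p(\mu)$, at the parameters $t_l=\lambda^{-l/2}$ [BL, §§3.2, 3.3, 5.2]. It yields
$$\|\hat f\|_{L^p(\mu)}\le\Big\|\sum_l\phi_l\Big\|_{L^p(\mu)}\lesssim\Big(\sum_lH_l^p\Big)^{1/p}\le\|vf\|_p.\qquad∎$$

## 6. Proof of Theorem 2

Put $\kappa=q/p'$ and $\mu=u^q\,d\xi$. In the first two examples, $s=1_U$ for a union $U$ of centred boxes. Such an $s$ is coordinatewise decreasing, and
$$\mathcal A^q=\sup_{K,x,\xi}\mu(\xi+K^\circ)\,|U\cap(x+K)|^\kappa.\tag{13}$$

### 6.1. Part 1 for $q\le p'$

We use a Riesz product on a hyperbolic cross, a device familiar from Temlyakov's work [T].

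Fix $m$, and let $M$ be a large integer depending on $m$. For $1\le j\le m$, let $z_j=(M^j,M^{m-j},0,\dots,0)$. Let $R_j$ be the centred box with half-sides $(2M^j,2M^{m-j},1,\dots,1)$. Put
$$U=\bigcup_jR_j,\qquad P(\xi)=\prod_{j=1}^m(1+\cos2\pi z_j\cdot\xi),\qquad u^q=P1_{[0,1]^d}.$$
Then $\mu$ is a probability measure, and $\int e^{-2\pi iz_j\cdot\xi}d\mu=1/2$.

Let $f$ be the indicator of $\bigcup_j(z_j+[-\frac18,\frac18]^d)\subset U$. On $[0,1]^d$ we have $|\hat f(\xi)|\gtrsim|\sum_je^{-2\pi iz_j\cdot\xi}|$. So $\|\hat f\|_{L^q(\mu)}\gtrsim m$, and $\mathcal N\gtrsim m^{1/p'}$.

We claim that
$$\mu(\xi+K^\circ)\,|U\cap(x+K)|\lesssim|K||K^\circ|,\tag{14}$$
uniformly in $m$. The right side is $O(1)$ by Santaló's inequality. As $\mu$ is a probability measure and $\kappa\le1$, (13) then gives $\mathcal A\lesssim1$.

Let $\varepsilon=2^{-m}/m$. If $|R_j\cap(x+K)|\le\varepsilon|K|$ for all $j$, then (14) follows from $P\le2^m$.

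Otherwise, $V=R_j\cap(x+K)$ has measure greater than $\varepsilon|K|$ for some $j$. Put $n=\lceil2^d/\varepsilon\rceil$. If some $y\in K$ lay outside $2nR_j$, the sets $V+iy/n$, $0\le i\le n$, would be disjoint subsets of $x+2K$. Their total measure is too large for that. So $K\subset2nR_j$, and $K^\circ\supset\delta R_j^*$ with $\delta=1/(2nd)$.

Expand $P$ into exponentials. A frequency involving some $z_i$ with $i>j$ has first coordinate of modulus at least $M^{j+1}/2$. A frequency involving some $z_i$ with $i<j$ has second coordinate of modulus at least $M^{m-j+1}/2$. Each such term has average $O(1/(\delta M))$ over any translate of $\delta R_j^*$. The remaining terms sum to $1+\cos2\pi z_j\cdot\xi$.

For $M$ large, therefore, $P$ has average at most $3$ on every translate of $\delta R_j^*$. Averaging over the translates centred in $\xi+2K^\circ$ gives $\mu(\xi+K^\circ)\le3|2K^\circ|$. Since $|U\cap(x+K)|\le|K|$, this proves (14).

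### 6.2. Part 1 for $p'<q\le p$

This example is in the spirit of [S, §4]. Let $m$ be a power of $2$. For $1\le j\le m$, let $R_j$ have half-sides $(2^j,2^{-j},1,\dots,1)$, and let $U=\bigcup R_j$. With $J$ running over the dyadic blocks of $\{1,\dots,m\}$, put
$$B_J=\bigcap_{j\in J}R_j^*,\qquad u^q=\sum_J|J|^{-\kappa}\frac{1_{B_J}}{|B_J|}.$$

Choose $0\le\phi\le1_{[-1,1]^d}$ with $\hat\phi\ge0$ everywhere and $\hat\phi\gtrsim1$ on $[-1,1]^d$. Let
$$f(x)=\sum_j\phi(2^{-j}x_1,2^jx_2,x_3,\dots,x_d).$$
The points lying in at least $n$ of the $R_j$ have measure $O(m2^{-n})$, so $\|f\|_p^p\lesssim m$. Also $\hat f\gtrsim|J|$ on $B_J$. Since $q\le p$,
$$\|u\hat f\|_q^q\gtrsim\sum_J|J|^{q/p}\ge m^{q/p}\log_2m.$$
Thus $\mathcal N\gtrsim(\log m)^{1/q}$.

To bound $\mathcal A_{\rm box}$, it suffices to consider boxes $R$ whose first two half-sides are $2^k$ and $2^{-i}$, with $i,k\in\mathbb Z$. Put $n=k-i+1$. Then
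$$|U\cap R|\lesssim\sum_j2^{-(j-k)_+-(i-j)_+},$$
$$\mu(\xi+R^*)\le\sum_J|J|^{-\kappa}2^{-(k-\max J)_+-(\min J-i)_+}\lesssim\sum_{\ell=1,2,4,\dots}\ell^{-\kappa}\Big(1+\frac{|n|}\ell\Big)2^{-(n-\ell)_+}.$$
For $n\ge1$, these two quantities are $O(n)$ and $O(n^{-\kappa})$. For $n\le0$, they are $O((1+|n|)2^n)$ and $O(1+|n|)$. In both cases $\mu(\xi+R^*)|U\cap R|^\kappa\lesssim1$.

Since $\kappa>1$, we may apply (2) and Theorem 1(a) to $U$ and $\mu$ with the exponents $(2,2\kappa)$. They show that the supremum in (13) is $O(1)$ as well. This completes part 1.

### 6.3. Part 2

Assume $\kappa<d-1$. For a large integer $H$, put
$$Q=H^\kappa,\qquad c=\frac1{40d},\qquad\varepsilon=\frac c{HQ},$$
$$Z=(\mathbb Z^d\cap[-H,H]^d)\setminus\{0\},\qquad W=\mathbb Z^d\cap[-Q,Q]^d.$$
Let $\phi$ be the uniform probability density on $[-\varepsilon,\varepsilon]^d$. Define
$$\nu=\sum_{z\in Z}\phi(\cdot-z),\qquad u^q=\sum_{\zeta\in W}\phi(\cdot-\zeta),\qquad s(x)^{p'}=\sigma(x)=\int_1^\infty\nu(tx)\frac{dt}t.$$
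Then $s$ is ray-decreasing, and $\sigma(E)=\int_0^1t^{d-1}\nu(E/t)\,dt$ for every Borel set $E$.

**Upper bound for $\mathcal A$.** Given $K$, let $k$ be the dimension of the span of $\mathbb Z^d\cap\frac12K$. Integer points of $\frac12K$ and of $K^\circ$ are orthogonal, because their inner product is an integer of modulus at most $\frac12$.

Taking differences of points, we see that a translate of $\frac14K$ contains $O(H^k)$ points of $Z$, and a translate of $\frac12K^\circ$ contains $O(Q^{d-k})$ points of $W$. The same bounds hold for $\nu$ and $\mu$, which are averages of translates of the counting measures. By covering, $\mu(\xi+K^\circ)\lesssim Q^{d-k}$ and
$$\sigma(x+K)\lesssim\int_0^1t^{d-1}\min(H^d,t^{-d}H^k)\,dt\lesssim H^k\log H.$$
Hence $\mathcal A^{p'}\lesssim H^d\log H$.

**Lower bound for $\mathcal N$.** Let $E=Z+[-2c/Q,2c/Q]^d$. For $1-\varepsilon\le t\le1$, the set $E/t$ contains the support of $\nu$. So $\sigma(E)\gtrsim\varepsilon H^d$.

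If $x\in E$ and $\xi\in\operatorname{supp}\mu$, then $x\cdot\xi$ is within $5dc=1/8$ of an integer. Thus $f=\sigma1_E$ satisfies $|\hat f|\gtrsim\sigma(E)$ on the support of $\mu$, while $\|vf\|_p=\sigma(E)^{1/p}$. Therefore
$$\mathcal N^{p'}\gtrsim\sigma(E)\,\mu(\mathbb R^d)^{1/\kappa}\gtrsim H^{d-1-\kappa}H^d.$$
It follows that $(\mathcal N/\mathcal A)^{p'}\gtrsim H^{d-1-\kappa}/\log H\to\infty$. ∎
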